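# Affine Fourier restriction: convex real analytic hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the extension operator
$$Ef(x)=\int_D e^{ix\cdot(\xi,\phi(\xi))}f(\xi)\,d\sigma(\xi),\qquad d\sigma=(\det\nabla^2\phi)^{\frac1{n+2}}\,d\xi,$$
where $\phi$ is convex and real analytic near a compact set $D\subset\mathbb R^n$. We prove the affine Stein–Tomas inequality $E:L^2(\sigma)\to L^{2(n+2)/n}$ in every dimension, with no hypothesis of curvature or finite type. We also prove the affine invariant estimates in a range beyond the Stein–Tomas exponent. The same results hold for smooth convex functions of finite line type. For convex polynomials they hold globally, with constants depending only on the dimension and the degree.

## 1. Introduction

This paper concerns the operator
$$Ef(x)=E_\phi f(x)=\int e^{ix\cdot\Phi(\xi)}f(\xi)\,d\sigma(\xi),\qquad x\in\mathbb R^{n+1}.$$
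Here $n\ge2$, $\phi$ is a smooth convex function of $n$ variables, $\Phi(\xi)=(\xi,\phi(\xi))$, and $d\sigma=(\det\nabla^2\phi)^{1/(n+2)}d\xi$ is affine surface measure. The inequality
$$\|Ef\|_{L^q(\mathbb R^{n+1})}\le C\|f\|_{L^p(\sigma)},\qquad q=\frac{n+2}{n}\,p', \tag{1.1}$$
is invariant under affine maps of $\mathbb R^{n+1}$. Its central case is
$$p=2,\qquad q=q_0:=\frac{2(n+2)}n .$$
On a compact set where $\nabla^2\phi$ is nondegenerate, this case is the Stein–Tomas theorem. The affine restriction problem asks whether $\sigma$ compensates for every degeneracy of the curvature.

For convex plane curves, Sjölin [Sj] showed that it does. For convex real analytic hypersurfaces of finite type, Lee and Oh [LO] proved the central case when $n=2,3$. They use a damped oscillatory integral estimate which is false for $n\ge5$.

We settle the central case for all convex real analytic hypersurfaces, in all dimensions. In fact we obtain (1.1) for all $q\ge q_*$, where $q_*<q_0$ depends only on $n$. The gain $q_0-q_*$ is small. We make no claim about the full conjectured range $q>2(n+1)/n$, about non-convex hypersurfaces, or about arbitrary smooth convex ones.

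Our starting point is an idea from Stein and Street's work on singular Radon transforms [SS]. A preparation theorem shows that finitely many Taylor coefficients control an analytic family. Analyticity therefore supplies, uniformly at all scales, a hypothesis that must be imposed in the smooth category. We apply their preparation theorem to the family of all affine rescalings of $\phi$, and conclude that the normalized rescalings lie in a compact set of non-affine analytic functions. We then prove (1.1) for every smooth convex function whose rescalings stay close to such a set.

## 2. A motivating example

This section is informal and is not used in the proofs.

Suppose first that $\phi$ is a polynomial. Restrict it to an ellipsoid, map the ellipsoid to the unit ball, subtract the affine part, and divide by the norm. The result lies on the unit sphere of a fixed finite dimensional space, however eccentric the ellipsoid was.

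Now consider the convex analytic function
$$\phi(\xi_1,\xi')=\frac{|\xi'|^2}{\xi_1}+|\xi'|^4$$
near $(1,0)$. Its graph contains a line segment, so it is not of finite type. The region $|\xi'|\approx\rho$ rescales to $|t'|^2/t_1+\rho^2|t'|^4$, which tends to a cone as $\rho\to0$. The limit is not a polynomial, and its Gaussian curvature vanishes identically. But it is analytic and not affine. The preparation theorem guarantees this much for every limit of normalized rescalings.

The region splits into about $\rho^{-(n-1)}$ sectors, each of which is an affine image of a well curved surface. The Stein–Tomas theorem applies to each sector, and $\ell^2$ decoupling sums the sectors with a loss $\rho^{-\epsilon}$. Two facts remove the loss.

- The sectors form a family of dimension $n-1$, so they decouple up to the exponent
$$s:=\frac{2(n+1)}{n-1}>q_0 .$$
- Waves from distant sectors travel in different directions, so they interact weakly.

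The room between $q_0$ and $s$ lets us turn the weak interaction into a power gain. The notation $s$ is kept throughout.

## 3. Rescalings

Let $B_r$ be the closed ball of radius $r$ about $0$ in $\mathbb R^n$, and put
$$d_\phi(\xi,\zeta)=\phi(\zeta)-\phi(\xi)-\nabla\phi(\xi)\cdot(\zeta-\xi)\ge0 .$$
For an invertible affine map $a(t)=\xi+At$, let $\phi_a(t)=d_\phi(\xi,a(t))$.

Given $h>0$, put $\tilde\phi=\phi_a/h$, $V=h|\det A|$ and $T(t,\tau)=(At,\nabla\phi(\xi)\cdot At+h\tau)$. Then $\Phi(a(t))=\Phi(\xi)+T(t,\tilde\phi(t))$ and $|\det T|=V$. A change of variables gives
$$a^*\sigma_\phi=V^{\frac n{n+2}}\sigma_{\tilde\phi},\qquad |E_\phi f(x)|=V^{\frac n{n+2}}\big|E_{\tilde\phi}(f\circ a)(T^*x)\big| . \tag{3.1}$$
In particular, rescaling does not change the constant in (1.1).

A *chart* is an invertible affine map with $a(B_1)\subset B_1$. Every chart satisfies $\|A\|\le1$ and $a(B_{2n})\subset B_{2n}$. The integer $M=M(n)\ge3$ below is fixed in Section 8.

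**Definition 3.1.** A *model class* is a compact set $\mathcal K\subset C^M(B_{2n})$ whose elements are convex, real analytic in the interior, and not affine. A smooth convex function $\phi$ on $B_{2n}$ is *$(\mathcal K,\gamma)$-tame* if for every chart $a$ there is $h_a>0$ such that $\tilde\phi=\phi_a/h_a$ lies within $\gamma$ of $\mathcal K$ in $C^M(B_{2n})$.

By analyticity, no element of $\mathcal K$ is affine on $B_1$. So there is $\gamma_0=\gamma_0(\mathcal K)>0$ such that, for $\gamma\le\gamma_0$,
$$\|\tilde\phi\|_{C^M(B_{2n})}\lesssim1,\qquad \inf_{\ell\text{ affine}}\ \sup_{B_1}|\tilde\phi-\ell|\gtrsim1 . \tag{3.2}$$
In this section and the next, implicit constants depend only on $n$ and $\mathcal K$.

If $\psi$ is convex and $\|\psi\|_{C^2(B_{2n})}\lesssim1$, then
$$|\nabla\psi(t)-\nabla\psi(t')|^2\lesssim d_\psi(t,t'),\qquad t,t'\in B_n . \tag{3.3}$$
Indeed, for $g=d_\psi(t,\cdot)$ and a small constant $c$, we have $0\le g(t'-c\nabla g(t'))\le g(t')-\frac c2|\nabla g(t')|^2$.

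## 4. The geometry of caps

Let $\phi$ be $(\mathcal K,\gamma_0)$-tame and write $d=d_\phi$. After multiplying $\phi$ by a constant, we may assume that the maximum of $d$ on $B_1\times B_1$ is $1$. For $\xi\in B_1$ and $H>0$, define
$$S(\xi,H)=\{\zeta\in B_1:d(\xi,\zeta)\le H\},\qquad \Delta(\xi,H)=H^{-n}|S(\xi,H)|^2\det\nabla^2\phi(\xi).$$
The *cap* $S=S(\xi,H)$ is a convex body, and equals $B_1$ when $H\ge1$. By John's theorem there is a chart with $a(B_1)\subset S\subset a(B_n)$. We call it a chart for $S$.

**Lemma 4.1.** *Let $a$ be a chart for $S=S(\xi,H)$, and let $\tilde\phi=\phi_a/h_a$.*

(a) *We have $d\lesssim H$ on $S\times S$. Hence $d$ is symmetric and satisfies the triangle inequality, up to constant factors.*

(b) *For $\zeta,\zeta'\in S$ and $e\in S-S$, we have $|e\cdot(\nabla\phi(\zeta)-\nabla\phi(\zeta'))|^2\lesssim H\,d(\zeta,\zeta')$.*

(c) *If $h\le H$ and $\zeta_1,\dots,\zeta_N\in S$ satisfy $d(\zeta_i,\zeta_j)>h$ for $i<j$, then $N\lesssim(H/h)^n$.*

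(d) *If $H\le1$, then $h_a\approx H$, and $\det\nabla^2\tilde\phi(t)\approx\Delta(a(t),H)$ whenever $a(t)\in S$.*

*Proof.* We have $d(a(t),a(t'))=h_a\,d_{\tilde\phi}(t,t')$, so $d\lesssim h_a$ on $S\times S$. The function $d(\xi,a(\cdot))/h_a$ differs from $\tilde\phi$ by an affine function, so (3.2) gives $h_a\lesssim H$. This proves (a), and with (3.3) it proves (b).

Convexity gives $S(\zeta,\lambda h)\subset\zeta+\lambda(S(\zeta,h)-\zeta)$ for $\lambda\ge1$. Therefore $|S(\zeta,\lambda h)|\le\lambda^n|S(\zeta,h)|$. Together with (a), this gives $|S(\zeta,H)|\approx|S|$ for $\zeta\in S$. In (c), the caps $S(\zeta_i,ch)$ are disjoint for a small constant $c$. They lie in $S(\xi,CH)$, and each has measure $\gtrsim(h/H)^n|S|$. This proves (c).

Let $H\le1$. If $S\ne B_1$, then $d(\xi,\cdot)$ takes the value $H$ on $S$. If $S=B_1$, then $d$ takes the value $1$ on $S\times S$. In either case $H\lesssim h_a$. Finally,
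$$\det\nabla^2\tilde\phi(t)=h_a^{-n}(\det A)^2\det\nabla^2\phi(a(t))$$
and $|\det A|\approx|S|$, which proves (d). ∎

## 5. Results

There is an exponent $q_*=q_*(n)<q_0$ for which the following theorems hold.

**Theorem 5.1.** *Let $\phi$ be real analytic on an open set $U\subset\mathbb R^n$, with $\nabla^2\phi\ge0$, and let $D\subset U$ be compact. Then there is $C=C(\phi,D)$ such that (1.1) holds for all $q\ge q_*$ and all $f$ supported in $D$.*

**Theorem 5.2.** *Let $\phi$ be a convex polynomial on $\mathbb R^n$ of degree at most $m$. Then (1.1) holds for all $q\ge q_*$, with no restriction on the support of $f$, and with $C=C(n,m)$.*

**Corollary 5.3.** *For $\phi$ as in Theorem 5.2,*
$$\Big\|(\det\nabla^2\phi)^{\frac1{2(n+2)}}(-i\nabla)\,e^{it\phi(-i\nabla)}g\Big\|_{L^{q_0}(\mathbb R^{n}\times\mathbb R)}\le C(n,m)\|g\|_{L^2(\mathbb R^n)} .$$

*Proof.* Take $p=2$, and take $f=(\det\nabla^2\phi)^{-1/(2(n+2))}\hat g$ on the set where the determinant is positive. ∎

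A smooth function has *finite line type* at $\xi$ if there is $m$ such that $\sum_{j=2}^m|(v\cdot\nabla)^j\phi(\xi)|>0$ for every unit vector $v$.

**Theorem 5.4.** *Theorem 5.1 remains true if $\phi$ is only $C^\infty$, provided it has finite line type at each point of $D$.*

All three theorems are deduced from Theorem 7.1 in Section 10.

## 6. Earlier work

Sjölin [Sj] proved the affine restriction theorem for convex plane curves, and showed that smoothness alone is not enough. Kenig, Ponce and Vega [KPV] obtained estimates like Corollary 5.3 in one dimension, and for certain nondegenerate phases in higher dimensions. Carbery and Ziesler [CZ] examined the question for convex hypersurfaces, and showed that the corresponding decay estimates can fail. Classes of radial surfaces are treated in [O1, CKZ1, Sh], and homogeneous polynomial surfaces in $\mathbb R^3$ in [CKZ2].

Without symmetry assumptions, the closest results known to us are the following.

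- Oberlin [O2] proved a weak form of (1.1) at $q=4$ in all dimensions. He assumes multiplicity bounds rather than convexity. This reaches $q_0$ only when $n=2$.
- Li [Li] used decoupling to treat smooth surfaces in $\mathbb R^3$, with an arbitrarily small loss.
- Lee and Oh [LO] considered convex analytic hypersurfaces of finite type. They proved the optimal Fourier decay for the measure damped by the square root of the curvature when $n=2,3$, and obtained it with a logarithmic loss when $n=4$. This gives (1.1) at $q_0$ for $n=2,3$. Examples of Cowling, Disney, Mauceri and Müller [CDMM] rule out this decay for $n\ge5$.

To our knowledge, then, Theorem 5.1 is new at $q_0$ for $n\ge4$ even under a finite type hypothesis, and is new below $q_0$ for every $n\ge2$.

The proof borrows several ideas besides that of [SS]. The use of finite generation to obtain Bernstein inequalities for analytic families goes back to Bautin; see [FY]. Lemma 4.1 is a variant of the cap geometry of Bruna, Nagel and Wainger [BNW]. Lemma 11.1 uses the iteration of Pramanik and Seeger [PS]. Li and Yang [LY] decouple along the set where the curvature degenerates, for surfaces in $\mathbb R^3$. Proposition 11.5 is a weighted relative of the refined decoupling of [GIOW]. Bilinear gains were used to sum affinely equivalent pieces of curves by Stovall [St].

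## 7. A more general restriction theorem

**Theorem 7.1.** *There is $q_*=q_*(n)<q_0$ with the following property. For every model class $\mathcal K$ there are $\gamma>0$ and $C<\infty$ such that (1.1) holds for every $(\mathcal K,\gamma)$-tame $\phi$, every $q\ge q_*$, and every $f$ supported in $B_{1/2}$.*

The function $\phi$ itself need not be analytic. The proof is in Section 11.

## 8. When the curvature is positive: known results

Call $\varphi$ *elliptic* if $\|\varphi-|t|^2/2\|_{C^M(B_3)}\le\epsilon_0$. Fix $q_1$ with $2(n+3)/(n+1)<q_1<q_0$, and define $p_1>2$ by $q_1=\frac{n+2}np_1'$.

**Theorem 8.1** (Stein–Tomas; Tao [T] with Tao–Vargas–Vega [TVV]). *If $M$ is large and $\epsilon_0$ is small, depending on $n$, then (1.1) holds for $(p,q)=(2,q_0)$ and for $(p,q)=(p_1,q_1)$, uniformly over elliptic $\varphi$ and $f$ supported in $B_2$.*

We fix such $M$ and $\epsilon_0$, with $M$ also large enough for stationary phase and $\epsilon_0$ small in terms of $n$. The pair $(p_1,q_1)$ is used only to pass below $q_0$.

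We say that finitely many sets $X_j$ *decouple with constants $c_j$* if
$$\Big\|\sum_ju_j\Big\|_s^2\le\sum_jc_j\|u_j\|_s^2$$
whenever each $u_j\in L^s$ has compact Fourier support in $X_j$. By Fubini's theorem and Minkowski's inequality, this property passes to preimages under an affine surjection.

**Theorem 8.2** (Bourgain–Demeter [BD]). *Let $1\le r\le n-1$, so that $s\le2(r+2)/r$. Let $G$ lie in a compact set of positive definite $r\times r$ matrices. Cut $[0,1]^r$ into $K^r$ equal cubes. For every $\epsilon>0$, the $K^{-2}$-neighborhoods of the graphs of $\frac12\langle Gz,z\rangle$ over these cubes decouple with constant $C_\epsilon K^\epsilon$, uniformly in $G$.*

We also need Strichartz estimates in which any transversal linear form serves as time. For $0\ne\theta\in\mathbb R^{n+1}$, write $dx=d\lambda_\tau\,d\tau$, where $\lambda_\tau$ is carried by the hyperplane $\theta\cdot x=\tau$. Put
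$$\|u\|_{\theta,\pm}=\big\|\,\|u\|_{L^{p_\pm}(\lambda_\tau)}\big\|_{L^{r_\pm}(d\tau)},\qquad \frac1{p_\pm}=\frac1{q_0}\pm\frac1{n(n+2)},\quad \frac1{r_\pm}=\frac1{q_0}\mp\frac1{2(n+2)} .$$
Then $2/r_\pm+n/p_\pm=n/2$ and $2<r_\pm<\infty$. Hölder's inequality gives
$$\|uu'\|_{q_0/2}\le\|u\|_{\theta,+}\|u'\|_{\theta,-}. \tag{8.1}$$
Let $\nu(\xi)=(-\nabla\phi(\xi),1)$ be the normal to the graph.

**Lemma 8.3.** *Suppose that $\phi_a/h$ is elliptic, and put $V=h|\det A|$ and $w=hV^{-2/(n+2)}$. Suppose that $0<\mu\le\theta\cdot\nu\le C'\mu$ on $a(B_3)$. Then, for $f$ supported in $a(B_2)$,*
$$\|Ef\|_{\theta,\pm}\le C(n,C')\,(w/\mu)^{\pm\frac1{2n}}\|f\|_{L^2(\sigma)} .$$

*Proof.* First let $\phi$ itself be elliptic and $\mu=1$. The normals over $B_3$ span $\mathbb R^{n+1}$ uniformly, so $|\theta|\approx1$. Projection along $\theta$ is injective on the graph over $B_3$ by Rolle's theorem, and its Jacobian is comparable to $1$.

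Take a cutoff supported in $B_3$ and equal to $1$ on $B_2$. Let $U(\tau)$ be the extension operator with this amplitude, restricted to $\theta\cdot x=\tau$. By Plancherel's theorem, $U(\tau)$ is uniformly bounded on $L^2$. By stationary phase, the kernel of $U(\tau)U(\tau')^*$ is $O(|x-x'|^{-n/2})=O(|\tau-\tau'|^{-n/2})$. The estimate follows from [KT, Theorem 1.2].

In general, use (3.1). The vector $\tilde\theta=T^{-1}\theta$ satisfies $\tilde\theta\cdot\tilde\nu=h^{-1}\theta\cdot\nu$. Multiplying $\theta$ by $c>0$ multiplies the mixed norm by $c^{\mp1/(2n)}$. The resulting factor is $V^{1/q_0-1/p_\pm}(h/\mu)^{\pm1/(2n)}=(w/\mu)^{\pm1/(2n)}$. ∎

## 9. Two facts about real analytic functions

The first fact was derived by Stein and Street from Galligo's division theorem.

**Theorem 9.1** ([SS, Theorem 9.1]). *Let $F(t,y)=\sum_\alpha t^\alpha F_\alpha(y)$ be real analytic near $(0,0)$. There are finitely many multi-indices $\alpha_k$ and real analytic germs $c_k$ such that, near $(0,0)$,*
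$$F(t,y)=\sum_kc_k(t,y)\,t^{\alpha_k}F_{\alpha_k}(y).$$

The second fact concerns the critical values of a gradient. For $\psi$ in a model class, put
$$W=\{\nabla\psi(t):t\in B_n,\ \det\nabla^2\psi(t)=0\},\qquad \psi^*(v)=\max_{t\in B_n}\,(v\cdot t-\psi(t)).$$

**Proposition 9.2.** *The set $W$ is a finite disjoint union of $C^2$ submanifolds $Y_1,\dots,Y_m$, each of dimension at most $n-1$. The function $\psi^*$ is $C^2$ on each $Y_i$, and $\overline{Y_i}\setminus Y_i\subset Y_1\cup\dots\cup Y_{i-1}$.*

*Proof.* Both $W$ and the graph of $\psi^*|_W$ are compact subanalytic sets. Apply the stratification theorem for subanalytic functions [DM], and order the strata by dimension. By Sard's theorem $W$ has measure zero, so no stratum has dimension $n$. ∎

## 10. Reduction to the general theorem

Theorems 5.1 and 5.4 are local. By (3.1) and Theorem 7.1, it suffices to find a model class $\mathcal K$ such that, for each $\gamma>0$, the function $\phi(r\,\cdot)$ is $(\mathcal K,\gamma)$-tame when $r$ is small. This means examining $\phi_a$ for $a(t)=\xi+At$ with $|\xi|,\|A\|\le r$.

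*Proof of Theorem 5.1.* We may assume that $\phi$ is not affine near $0$, since otherwise $\sigma$ vanishes there. Apply Theorem 9.1, with $y=(\xi,A)$, to
$$F(t,\xi,A)=\phi(\xi+At)-\phi(\xi)-\nabla\phi(\xi)\cdot At .$$
The resulting identity extends to small complex $t$, with bounded $c_k$. Both $F$ and the terms $t^\alpha F_\alpha(\xi,A)$ are unchanged by $(t,A)\mapsto(\lambda t,\lambda^{-1}A)$. Using this with one small fixed $\lambda$, we find $r$ and $C$ such that
$$\sup_{t\in\mathbb C^n,\ |t|<3n}|F(t,\xi,A)|\le C\max_k|F_{\alpha_k}(\xi,A)|,\qquad |\xi|,\|A\|\le r. \tag{10.1}$$

Let $h_a$ be the maximum on the right. If $A$ is invertible then $h_a>0$, because $\phi$ is not affine on any open set near $0$.

Let $\mathcal K$ consist of the holomorphic functions on $\{|t|<3n\}$ which are bounded by $C$, are real and convex on $B_{2n}$, vanish with their gradients at $0$, and whose Taylor coefficients of index $\alpha_k$ have maximum modulus $1$. By Montel's theorem, $\mathcal K$ is a model class. By (10.1), it contains every $\phi_a/h_a$. ∎

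*Proof of Theorem 5.2.* Fix a norm on the polynomials of degree at most $m$. Let $\mathcal K_m$ consist of those which have norm $1$, are convex on $B_{2n}$, and vanish with their gradients at $0$. If $\phi$ is not affine, then $\phi(r\,\cdot)$ is $(\mathcal K_m,0)$-tame for every $r>0$. Let $r\to\infty$. ∎

*Proof of Theorem 5.4.* Near $0$ we have $\sum_{j=2}^m|(v\cdot\nabla)^j\phi|\ge c$ for all unit vectors $v$. Let $Q_a$ be the Taylor polynomial of $\phi_a$ of degree $m$, and put $h_a=\|Q_a\|$. Testing along the longest axis of $A$ gives $h_a\gtrsim\|A\|^m$. On the other hand, $\|\phi_a-Q_a\|_{C^M(B_{2n})}\lesssim\|A\|^{m+1}$.

So $\phi_a/h_a$ is within $O(r)$ of a polynomial of norm $1$. Every limit of such functions as $r\to0$ is convex, and hence lies in $\mathcal K_m$. By compactness, the distance from $\phi_a/h_a$ to $\mathcal K_m$ tends to $0$ uniformly as $r\to0$. ∎

## 11. Proof of the general restriction theorem (Theorem 7.1)

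Fix $\mathcal K$, and put
$$c_1=\frac1{4n^3(n+1)(n+2)},\qquad \epsilon=\frac{c_1}{256n}.$$
We shall choose parameters $\rho_0,\beta,\eta,L,R,\kappa$, in that order, depending only on $n$ and $\mathcal K$. The symbol $C_*$ denotes constants that depend on $n$ and $\mathcal K$ but not on these parameters. Constants implicit in $\lesssim$ may depend on the parameters.

### 11.1. Decoupling near the degenerate set

Let $\psi\in\mathcal K$. For a compact set $F\subset\mathbb R^n$, let $Z(F)=\{t\in B_n:\nabla\psi(t)\in F\}$, and let $\Gamma(F)$ be the graph of $\psi$ over $Z(F)$.

**Lemma 11.1.** *Let $F$ be a compact subset of a stratum $Y$ from Proposition 9.2. There is $C_F$ such that, for every $0<\rho<1$, the set $F$ is covered by finitely many compact sets $F_j\subset Y$ with these properties:*

(i) *$d_\psi<\rho$ on $Z(F_j)\times Z(F_j)$;*

(ii) *some neighborhoods of the sets $\Gamma(F_j)$ decouple with constant $C_F\rho^{-\epsilon/2}$.*

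*Proof.* Constants in this proof may depend on $\psi$ and $F$. Let $r=\dim Y$. If $r=0$, take the points of $F$ as the $F_j$; note that $d_\psi(t,t')=0$ when $\nabla\psi(t)=\nabla\psi(t')$.

Let $r\ge1$. A finite union costs only a constant. So we may assume $F=v(I_0)$, where $v$ is a $C^2$ parametrization of part of $Y$, defined near a closed cube $I_0\subset\mathbb R^r$. Define affine functions on $\mathbb R^{n+1}$ by
$$\ell_y(t,\tau)=\tau-v(y)\cdot t+\psi^*(v(y)).$$
Their Hessian in $y$ is a continuous matrix function $G(y,t)$.

Let $X=(t,\psi(t))$, where $t\in B_n$, $\nabla\psi(t)=v(y')$ and $y'\in I_0$. For each $y$ there is $t_1\in B_n$ with $\nabla\psi(t_1)=v(y)$, and for any such $t_1$,
$$\ell_y(X)=d_\psi(t_1,t). \tag{11.1}$$
Thus $y\mapsto\ell_y(X)$ vanishes at $y'$, and by (3.3) it is $\gtrsim|y-y'|^2$ near $y'$. Hence its gradient vanishes at $y'$, and $G(y',t)$ lies in a fixed compact set of positive definite matrices.

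Choose an integer $K\ge2$ so large that Theorem 8.2 holds for these matrices with constant $K^\epsilon$. Then choose $\delta$ much smaller than $K^{-2}$. Cut $I_0$ into equal cubes $I$, and take a finite smooth partition of unity $\{\chi_i(t)\}$ near $B_n$. Make both so fine that $G$ varies by at most $\delta$ on each $I\times\operatorname{supp}\chi_i$. These choices do not depend on $\rho$.

Fix $I$ and $i$. For a cube $I'\subset I$, put
$$\Gamma_i(I')=\Gamma(v(I'))\cap\{t\in\operatorname{supp}\chi_i\}.$$
Suppose that $\Gamma_i(I)$ is nonempty, and let $G_0=G(y',t)$ for one of its points. Let $I'=y+[0,l]^r\subset I$. The affine map
$$\pi=\big(-l^{-1}G_0^{-1}\nabla_y\ell_y,\ l^{-2}\ell_y\big):\mathbb R^{n+1}\to\mathbb R^{r+1}$$
is surjective, since $Dv(y)$ is injective and $\partial_\tau\ell_y=1$. If $X\in\Gamma_i(I')$ corresponds to $y'=y+lz$, Taylor's formula at $y'$ gives
$$\pi(X)=\big(z,\tfrac12\langle G_0z,z\rangle\big)+O(\delta).$$
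By Theorem 8.2, some neighborhoods of the sets $\Gamma_i(I'')$ decouple with constant $K^\epsilon$, as $I''$ ranges over the $K^r$ equal subcubes of $I'$.

Iterate this $k$ times, starting from $I$. For the final cubes $I_j$, sufficiently small neighborhoods of the sets $\Gamma_i(I_j)$ decouple with constant $K^{k\epsilon}$.

Put $F_j=v(I_j)$. Suppose that $u_j$ has Fourier support sufficiently close to $\Gamma(F_j)$. By compactness, the multiplier $\chi_i$ takes $u_j$ to a function with Fourier support in the chosen neighborhood of $\Gamma_i(I_j)$. These multipliers are bounded on $L^s$. Summing over the fixed number of pairs $(I,i)$, we obtain decoupling with constant $O(K^{k\epsilon})$.

Finally, (11.1) gives $d_\psi\le CK^{-2k}$ on $Z(F_j)\times Z(F_j)$. Take the least $k\ge0$ with $CK^{-2k}<\rho$. ∎

**Proposition 11.2.** *For every $0<\rho_0<1$ there is $\beta>0$ with the following property. If $\varphi$ lies within $\beta$ of $\mathcal K$ in $C^2(B_{2n})$, then there are finitely many compact sets $Z_j\subset B_n$ and numbers $\rho_j\in[\beta,\rho_0]$ such that:*

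(a) *$d_\varphi\le\rho_j$ on $Z_j\times Z_j$;*

(b) *the $\beta$-neighborhoods of the graphs of $\varphi$ over the $Z_j$ decouple with constants $\rho_j^{-\epsilon}$;*

(c) *if $t\in B_n$ and $\det\nabla^2\varphi(t)\le\beta$, then $\{t'\in B_n:d_\varphi(t,t')\le\beta\}$ is contained in a single $Z_j$.*

*Proof.* Fix $\psi\in\mathcal K$, and treat its strata $Y_1,\dots,Y_m$ in order. Suppose that $Y_1,\dots,Y_{i-1}$ have been covered by the interiors of finitely many compact sets. The uncovered part $F$ of $Y_i$ is then compact.

Apply Lemma 11.1 to $F$, with $\rho\le\rho_0$ so small that $mC_F\rho^{-\epsilon/2}\le\rho^{-\epsilon}$. Give each resulting set $F_j$ the number $\rho_j=\rho$. Then replace $F_j$ by a compact neighborhood of it in $\mathbb R^n$. By compactness, (i) and (ii) persist if this neighborhood is small enough.

After $m$ steps, the interiors of the $F_j$ cover $W$. By the Cauchy–Schwarz inequality over the $m$ strata, some neighborhoods of all the sets $\Gamma(F_j)$ decouple with constants $\rho_j^{-\epsilon}$.

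Put $Z_j=Z(F_j)$. If $\beta_\psi$ is small, then (a) and (b) hold with $\beta=\beta_\psi$ for all $\varphi$ within $\beta_\psi$ of $\psi$. So does (c). Otherwise there would be counterexamples $(\varphi_k,t_k)$ with $\beta_k\to0$, $\varphi_k\to\psi$ and $t_k\to t$. Then $\nabla\psi(t)\in W$, so $\nabla\psi(t)$ is interior to some $F_j$. Choose $t'_k\in B_n\setminus Z_j$ with $d_{\varphi_k}(t_k,t_k')\le\beta_k$. Any limit point $t'$ satisfies $d_\psi(t,t')=0$, so $\nabla\psi(t')=\nabla\psi(t)$ by (3.3). This contradicts $t_k'\notin Z_j$.

Cover $\mathcal K$ by finitely many balls with centers $\psi$ and radii $\beta_\psi/2$. Take $\beta$ smaller than all these radii and all the corresponding $\rho_j$. ∎

The number $\rho_0$ is specified in the proof of Proposition 11.5. From now on, $\phi$ is $(\mathcal K,\gamma)$-tame with $\gamma=\min(\gamma_0,\beta)$, and is normalized as in Section 4.

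### 11.2. Cells

Take $\eta=\min(|B_1|^2,\beta/C_*)$ and $L=C_*/\beta$, with $C_*$ large. If $\xi\in B_{1/2}$ and $\det\nabla^2\phi(\xi)>0$, let $h(\xi)$ be the largest $h\in\{1,\frac12,\frac14,\dots\}$ with $\Delta(\xi,h)\ge\eta$.

Such an $h$ exists. Indeed,
$$\{\xi+v:\langle\nabla^2\phi(\xi)v,v\rangle\le h\}\subset S(\xi,h)\quad\Longrightarrow\quad\Delta(\xi,h)\ge|B_1|^2, \tag{11.2}$$
and the inclusion holds for all small $h$.

The constant $R\ge10$ below is specified in the proof of Lemma 11.6.

**Lemma 11.3.** *There is a dyadic $\kappa<1$ with the following property. Let $h(\xi)=h$, and put $b(t)=\xi+(\kappa h)^{1/2}(\nabla^2\phi(\xi))^{-1/2}t$. Then $b(B_R)\subset B_1$, the function $\phi_b/(\kappa h)$ is elliptic, and*
$$b(B_1)\subset S(\xi,\kappa h)\subset b(B_2),\qquad b(B_3)\subset S(\xi,5\kappa h).$$
*Moreover, $h(\zeta)\ge\kappa h$ for every $\zeta\in B_{1/2}\cap S(\xi,R\kappa h)$.*

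*Proof.* Let $a$ be a chart for $S(\xi,h)$. By (3.2) and Lemma 4.1(d), the eigenvalues of $\nabla^2\tilde\phi$ at $a^{-1}(\xi)$ lie between $\eta/C_*$ and $C_*$. Hence the linear part of $a^{-1}\circ b$ has norm at most $C_*(\kappa/\eta)^{1/2}$. Since $\|A\|\le1$, we have $b(B_R)\subset B_1$ for small $\kappa$.

The quadratic Taylor polynomial of $\phi_b/(\kappa h)$ is $|t|^2/2$. Its derivatives of order $3\le j\le M$ on $B_R$ are at most $C_*\kappa^{-1}(\kappa/\eta)^{j/2}$. So it tends to $|t|^2/2$ in $C^M(B_R)$ as $\kappa\to0$, uniformly in $\phi$ and $\xi$.

Together with convexity, this gives the displayed inclusions, and also $S(\xi,R\kappa h)\subset b(B_{R-2})$. On $b(B_R)$ the Hessian of $\phi$ varies by a factor of at most $2$. Thus (11.2) applies to $(\zeta,\kappa h)$, which proves the last assertion. ∎

Fix a dyadic $h\le1$. Choose a point of the set $\{h(\xi)=h\}$, remove its cap of height $\kappa h$, and repeat with what remains. By Lemma 4.1(c) the process stops. It partitions the set into Borel sets $P$, which we call *cells* of height $h_P=h$.

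Each cell has a center $\xi_P$, a cap $S_P=S(\xi_P,\kappa h_P)\supset P$, and a map $b_P$ from Lemma 11.3. The cells of all heights partition $B_{1/2}$ up to a $\sigma$-null set.

Below, $f_P$ denotes a function supported in $P$, and $u_P=Ef_P$. Theorem 8.1 and (3.1) give
$$\|u_P\|_{q_0}\lesssim\|f_P\|_{L^2(\sigma)},\qquad\|u_P\|_{q_1}\lesssim\|f_P\|_{L^{p_1}(\sigma)} . \tag{11.3}$$

### 11.3. Weighted decoupling for cells

For a positive weight $\omega$, put
$$J(u,\omega)=\int_{\mathbb R^{n+1}}|u|^s\,\omega^{1-s/2}.$$

**Lemma 11.4.** *Suppose that the $\beta$-neighborhoods of compact sets $X_j$ decouple with constants $c_j$. Let $u_j$ be bounded with Fourier support in $X_j$, and suppose $0<\omega_j(x)\le\omega_j(y)(1+\beta|x-y|)^{n+2}$ for all $x,y$. Then*
$$J\Big(\sum u_j,\sum\omega_j\Big)\le C(n)\sum c_j^{s/2}J(u_j,\omega_j).$$

*Proof.* Let $u=\sum u_j$ and $\omega=\sum\omega_j$. Fix a nonzero Schwartz function $\chi$ with Fourier support in the open unit ball, and put $\chi_y(x)=\beta^{(n+1)/s}\chi(\beta(x-y))$. Decoupling and Hölder's inequality give
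$$\|\chi_yu\|_s^s\le\Big(\sum c_j\|\chi_yu_j\|_s^2\Big)^{s/2}\le\omega(y)^{s/2-1}\sum c_j^{s/2}\omega_j(y)^{1-s/2}\|\chi_yu_j\|_s^s .$$
Divide by $\omega(y)^{s/2-1}$ and integrate in $y$. The weight $\omega$ obeys the same growth condition as the $\omega_j$. For any such weight,
$$\int\omega(y)^{1-s/2}|\chi_y(x)|^s\,dy\approx\omega(x)^{1-s/2},$$
with constants depending only on $n$. The lemma follows. ∎

For a cap $S$, define
$$|x|_S=\sup_{\zeta,\zeta'\in S}|x\cdot(\Phi(\zeta)-\Phi(\zeta'))| .$$
Say that a weight $\omega$ is *adapted* to the cell $P$ if $0<\omega(x)\le\omega(y)(1+|x-y|_{S_P}/L)^{n+2}$ for all $x,y$.

**Proposition 11.5.** *Let $h\le H\le1$ be dyadic. Let $\mathcal F$ be a family of cells of height $h$ whose caps $S_P$ lie in $S=S(\xi,H)$. If each $\omega_P$ is adapted to $P$, then*
$$J\Big(\sum_{\mathcal F}u_P,\sum_{\mathcal F}\omega_P\Big)\lesssim(H/h)^{\epsilon s}\sum_{\mathcal F}J(u_P,\omega_P).$$

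*Proof.* Fix $h$, and let $\Lambda(H)$ be the best constant multiplying the sum on the right. If $H\le C_*h/\beta$, then $\mathcal F$ has boundedly many elements by Lemma 4.1(c). Since $1-s/2<0$, it follows that $\Lambda(H)\lesssim1$.

Let $H>C_*h/\beta$. Take a chart $a$ for $S$, and apply Proposition 11.2 to $\tilde\phi=\phi_a/h_a$. Let $P\in\mathcal F$ and $t_P=a^{-1}(\xi_P)$. The definition of $h(\xi_P)$ gives $\Delta(\xi_P,H)<\eta$. Lemma 4.1(d) then gives
$$\det\nabla^2\tilde\phi(t_P)\le\beta,\qquad d_{\tilde\phi}(t_P,\cdot)\le h/h_a\le\beta\quad\text{on }a^{-1}(S_P).$$
By Proposition 11.2(c), the whole set $a^{-1}(S_P)$ lies in one $Z_j$. Choosing one such $j$ for each $P$ partitions $\mathcal F$ into families $\mathcal F_j$. We discard the empty ones.

By Proposition 11.2(a), the caps of the cells in $\mathcal F_j$ lie in a cap of dyadic height $H_j$, where
$$h\le\rho_jH\le H_j\le C_*\rho_jH .$$

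Now pass to the variable $T^*x$ of (3.1). By (3.2), $|x|_{S_P}\le|x|_S\le C_*|T^*x|$. By the choice of $L$, the weights $\sum_{\mathcal F_j}\omega_P$ therefore satisfy the growth condition of Lemma 11.4 in this variable. That lemma and Proposition 11.2(b) show that $\mathcal F$ satisfies the desired inequality with constant
$$C(n)\max_j\rho_j^{-\epsilon s/2}\Lambda(H_j).$$

Choose $\rho_0$ so that $C_*\rho_0<1$ and $C(n)C_*^{\epsilon s}\rho_0^{\epsilon s/2}\le1$. This choice does not involve the later parameters. Then $H_j<H$, and a bound $\Lambda(H_j)\le C(H_j/h)^{\epsilon s}$ for all smaller heights implies $\Lambda(H)\le C(H/h)^{\epsilon s}$ with the same $C$. Induction on $H$ completes the proof. ∎

### 11.4. The interaction of two cells

**Lemma 11.6.** *If $h_{P'}\le h_P$, then*
$$\|u_Pu_{P'}\|_{q_0/2}\lesssim\Big(\frac{h_{P'}}{h_P+d(\xi_P,\xi_{P'})}\Big)^{\frac1{8n}}\|f_P\|_{L^2(\sigma)}\|f_{P'}\|_{L^2(\sigma)} .$$

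*Proof.* Normalize both $L^2$ norms to be $1$, and put $H=d(\xi_P,\xi_{P'})$. If $H\le R\kappa h_P$, then $h_{P'}\ge\kappa h_P$ by Lemma 11.3, and (11.3) suffices.

Assume $H>R\kappa h_P$, and put
$$g(\zeta)=H^{-1}(\xi_P-\xi_{P'})\cdot(\nabla\phi(\zeta)-\nabla\phi(\xi_{P'})).$$
Then $g(\xi_{P'})=0$. Also $Hg(\xi_P)=d(\xi_P,\xi_{P'})+d(\xi_{P'},\xi_P)$, so $1\le g(\xi_P)\le C_*$.

Both $b_P(B_3)$ and $b_{P'}(B_3)$ lie in $S(\xi_P,C_*H)$. By Lemma 4.1(b),
$$|g-g(\xi_P)|\le C_*R^{-1/2}\ \text{ on }b_P(B_3),\qquad |g|\le\rho:=C_*(\kappa h_{P'}/H)^{1/2}\ \text{ on }b_{P'}(B_3).$$
Choose $R$ so that $C_*R^{-1/2}\le\frac12$. Then $\rho\le\frac12$ as well.

Since $g$ is an affine function of $\nabla\phi$, there is a vector $\theta$ with $\theta\cdot\nu=g+2\rho$. This function is comparable to $1$ on $b_P(B_3)$, and to $\rho$ on $b_{P'}(B_3)$. Let $w_P$ and $w_{P'}$ be the numbers $w$ of Lemma 8.3 for the two cells. That lemma and (8.1) give
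$$\|u_Pu_{P'}\|_{q_0/2}\lesssim(\rho\,w_P/w_{P'})^{\frac1{2n}} .$$
Next take $\theta=(0,\dots,0,1)$, for which $\theta\cdot\nu=1$, and exchange the roles of the cells. This gives
$$\|u_Pu_{P'}\|_{q_0/2}\lesssim(w_{P'}/w_P)^{\frac1{2n}} .$$
The geometric mean of the two bounds is $\rho^{1/(4n)}$. Since $H\gtrsim h_P$, the lemma follows. ∎

### 11.5. Summing the cells

**Lemma 11.7.** *Let $\mathcal F$ be as in Proposition 11.5, with $N$ elements, and suppose $\|f_P\|_{L^2(\sigma)}\le1$. Then*
$$\Big\|\sum_{\mathcal F}u_P\Big\|_{q_0}\lesssim(H/h)^\epsilon N^{\frac12-c_1}.$$

*Proof.* Discard the cells with $u_P=0$. Let $k_P$ be the multiple of $(1+|x|_{S_P}/L)^{-n-2}$ with integral $1$, and put $U_P=|u_P|*k_P$.

In the coordinates given by $b_P$, the norm $|x|_{S_P}$ is comparable to the Euclidean norm. In the same coordinates, a modulation of $u_P$ has Fourier support in a fixed ball. Hence $|u_P|\lesssim U_P$.

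A translate of $u_P$ is the extension of a modulation of $f_P$. So Minkowski's inequality shows that $\|U_P\|_{q_0}\lesssim1$, and that the bound of Lemma 11.6 holds for $U_PU_{P'}$.

The weight $\omega_P=U_P^{2/n}$ is adapted to $P$. Since $s+\frac2n(1-\frac s2)=q_0$, we have
$$J(u_P,\omega_P)\lesssim\int U_P^{q_0}\lesssim1 .$$
Put $u=\sum u_P$ and $\omega=\sum\omega_P$. Hölder's inequality and Proposition 11.5 give
$$\|u\|_{q_0}\le J(u,\omega)^{\frac1s}\Big(\int\omega^{n+2}\Big)^{\frac1{q_0}-\frac1s}\lesssim(H/h)^\epsilon N^{\frac1s}\Big(\int\omega^{n+2}\Big)^{\frac1{(n+1)(n+2)}} . \tag{11.4}$$

Expand $\omega^{n+2}$ and apply Hölder's inequality to each term, keeping two factors together. This gives
$$\int\omega^{n+2}\lesssim N^n\sum_{P,P'}\|U_PU_{P'}\|_{q_0/2}^{2/n}\lesssim N^n\sum_{P,P'}\Big(1+\frac{d(\xi_P,\xi_{P'})}h\Big)^{-\frac1{4n^2}} .$$
By Lemma 4.1(c), the $j$-th nearest center to $\xi_P$ satisfies $1+d/h\gtrsim j^{1/n}$. Hence $\int\omega^{n+2}\lesssim N^{n+2-1/(4n^3)}$. Insert this in (11.4), and use $\frac1s+\frac1{n+1}=\frac12$. ∎

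The next proposition removes all dependence on the heights.

**Proposition 11.8.** *If $\mathcal F$ is any family of $N$ cells and $\|f_P\|_{L^2(\sigma)}\le1$, then*
$$\Big\|\sum_{\mathcal F}u_P\Big\|_{q_0}\lesssim N^{\frac12-\frac{c_1}2}.$$

*Proof.* Assume $N\ge2$, and take a power $\lambda$ of $2$ with $N^{32n}\le\lambda<2N^{32n}$. For $i\ge0$, let the $i$-th block consist of the cells of $\mathcal F$ with $\lambda^{-i-1}<h_P\le\lambda^{-i}$.

Put $H_i=\lambda^{1-i}$. Divide the $i$-th block into *clusters* as follows. Choose a center $\zeta$ of one of its cells, group all cells of the block whose centers lie in $S(\zeta,H_i)$, and repeat with the remaining cells.

By Lemma 4.1(a) and (c), each cluster has centers within distance $H_i$ of only boundedly many other clusters of its block. We may therefore color all clusters with boundedly many colors so that two distinct clusters of one color satisfy one of the following:

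- they lie in the same block $i$, and their centers are at mutual distance at least $H_i$;
- they lie in blocks whose indices differ by at least $2$.

In both cases, Lemma 11.6 gives $\|u_Pu_{P'}\|_{q_0/2}\lesssim\lambda^{-1/(8n)}$ for $P$ in one cluster and $P'$ in the other.

Fix a color. For a cluster $\mathcal C$ with $N_{\mathcal C}$ cells, write $u_{\mathcal C}=\sum_{P\in\mathcal C}u_P$. Pointwise,
$$\Big|\sum_{\mathcal C}u_{\mathcal C}\Big|\le\max_{\mathcal C}|u_{\mathcal C}|+N\max_{\mathcal C\ne\mathcal C'}|u_{\mathcal C}u_{\mathcal C'}|^{1/2}.$$
The last term has $L^{q_0}$ norm $\lesssim N(N^2\lambda^{-1/(8n)})^{1/2}\le1$.

A cluster in block $i$ contains $O(\log\lambda)$ different heights $h$. Its caps $S_P$ lie in one cap of dyadic height $H\le\min(1,C_*H_i)$, and $H/h\lesssim\lambda^2$. Applying Lemma 11.7 to each height gives
$$\|u_{\mathcal C}\|_{q_0}\lesssim\lambda^{2\epsilon}(\log\lambda)\,N_{\mathcal C}^{\frac12-c_1}.$$
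Since $q_0(\frac12-c_1)\ge1$ and $\lambda^{2\epsilon}\lesssim N^{c_1/4}$, we conclude that
$$\Big\|\max_{\mathcal C}|u_{\mathcal C}|\Big\|_{q_0}\le\Big(\sum_{\mathcal C}\|u_{\mathcal C}\|_{q_0}^{q_0}\Big)^{1/q_0}\lesssim N^{\frac12-\frac{3c_1}4}\log N .$$
Summing over the colors proves the proposition. ∎

*Proof of Theorem 7.1.* Put $f_P=f1_P$, and define $p_*>2$ by $1/p_*=1/2-c_1/4$. List the cells with $f_P\ne0$ in decreasing order of $\|f_P\|_{L^2(\sigma)}$. The cells in positions $2^k,\dots,2^{k+1}-1$ satisfy
$$\|f_P\|_{L^2(\sigma)}\le2^{-k/p_*}\Big(\sum_{P'}\|f_{P'}\|_{L^2(\sigma)}^{p_*}\Big)^{1/p_*}.$$
Apply Proposition 11.8 to each of these groups, and sum the series $\sum_k2^{-kc_1/4}$. The result is
$$\|Ef\|_{q_0}\lesssim\Big(\sum_P\|f_P\|_{L^2(\sigma)}^{p_*}\Big)^{1/p_*}. \tag{11.5}$$
Since $p_*>2$, this proves (1.1) at $q_0$.

By (11.3), we also have $\|Ef\|_{q_1}\lesssim\sum_P\|f_P\|_{L^{p_1}(\sigma)}$. Interpolate between this bound and (11.5) by the complex method, with parameter $\vartheta=c_1/8$. We obtain
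$$\|Ef\|_{q_*}\lesssim\Big(\sum_P\|f_P\|_{L^p(\sigma)}^{r}\Big)^{1/r},$$
where
$$\frac1{q_*}=\frac{1-\vartheta}{q_0}+\frac\vartheta{q_1},\qquad\frac1p=\frac{1-\vartheta}2+\frac\vartheta{p_1},\qquad\frac1r=\frac{1-\vartheta}{p_*}+\vartheta .$$
Here $q_*<q_0$ depends only on $n$, and $q_*=\frac{n+2}np'$. Moreover $r\ge p$, because $\vartheta\le(1-\vartheta)c_1/4$. Thus (1.1) holds at $q_*$. Interpolation with $\|Ef\|_\infty\le\|f\|_{L^1(\sigma)}$ gives every $q\ge q_*$. ∎

## 12. A final remark

Theorem 5.1 was stated for a single function, but the preparation theorem also gives uniformity in analytic families. This holds even when the curvature of some members vanishes identically.

**Proposition 12.1.** *Let $\phi(\xi,z)$ be real analytic on an open set $U\times U'$, with $\nabla_\xi^2\phi\ge0$. Let $D\subset U$ and $D'\subset U'$ be compact. Then the constant of Theorem 5.1 for $\phi(\cdot,z)$ on $D$ can be taken independent of $z\in D'$.*

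*Proof.* By compactness, it suffices to work near one point of $D\times D'$, which we take to be the origin. Apply Theorem 9.1 as in Section 10, now with $y=(\xi,A,z)$. Then (10.1) holds with one constant and one list of multi-indices for all small $z$. For each such $z$, either $\phi(\cdot,z)$ is affine near $0$ and there is nothing to prove, or its normalized rescalings lie in a model class that does not depend on $z$. Theorem 7.1 completes the proof. ∎

## References

[BD] J. Bourgain and C. Demeter, *The proof of the $\ell^2$ decoupling conjecture*, Ann. of Math. 182 (2015).

[BNW] J. Bruna, A. Nagel and S. Wainger, *Convex hypersurfaces and Fourier transforms*, Ann. of Math. 127 (1988).

[CDMM] M. Cowling, S. Disney, G. Mauceri and D. Müller, *Damping oscillatory integrals*, Invent. Math. 101 (1990).

[CKZ1] A. Carbery, C. Kenig and S. Ziesler, *Restriction for flat surfaces of revolution in $\mathbb R^3$*, Proc. Amer. Math. Soc. 135 (2007).

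[CKZ2] A. Carbery, C. Kenig and S. Ziesler, *Restriction for homogeneous polynomial surfaces in $\mathbb R^3$*, Trans. Amer. Math. Soc. 365 (2013).

[CZ] A. Carbery and S. Ziesler, *Restriction and decay for flat hypersurfaces*, Publ. Mat. 46 (2002).

[DM] L. van den Dries and C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996).

[FY] J.-P. Françoise and Y. Yomdin, *Bernstein inequalities and applications to analytic geometry and differential equations*, J. Funct. Anal. 146 (1997).

[GIOW] L. Guth, A. Iosevich, Y. Ou and H. Wang, *On Falconer's distance set problem in the plane*, Invent. Math. 219 (2020).

[KPV] C. Kenig, G. Ponce and L. Vega, *Oscillatory integrals and regularity of dispersive equations*, Indiana Univ. Math. J. 40 (1991).

[KT] M. Keel and T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).

[Li] J. Li, *Affine restriction estimates for surfaces in $\mathbb R^3$ via decoupling*, arXiv preprint.

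[LO] S. Lee and S. Oh, *Damping oscillatory integrals of convex analytic functions*, arXiv preprint (2025).

[LY] J. Li and T. Yang, *Decoupling for smooth surfaces in $\mathbb R^3$*, arXiv preprint (2021).

[O1] D. Oberlin, *A uniform Fourier restriction theorem for surfaces in $\mathbb R^3$*, Proc. Amer. Math. Soc. 132 (2004).

[O2] D. Oberlin, *A uniform Fourier restriction theorem for surfaces in $\mathbb R^d$*, Proc. Amer. Math. Soc. 140 (2012).

[PS] M. Pramanik and A. Seeger, *$L^p$ regularity of averages over curves and bounds for associated maximal operators*, Amer. J. Math. 129 (2007).

[Sh] B. Shayya, *Affine restriction for radial surfaces*, Math. Z. 262 (2009).

[Sj] P. Sjölin, *Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in $\mathbb R^2$*, Studia Math. 51 (1974).

[SS] E. M. Stein and B. Street, *Multi-parameter singular Radon transforms III: real analytic surfaces*, Adv. Math. 229 (2012); arXiv:1105.4589.

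[St] B. Stovall, *Uniform estimates for Fourier restriction to polynomial curves in $\mathbb R^d$*, Amer. J. Math. 138 (2016).

[T] T. Tao, *A sharp bilinear restriction estimate for paraboloids*, Geom. Funct. Anal. 13 (2003).

[TVV] T. Tao, A. Vargas and L. Vega, *A bilinear approach to the restriction and Kakeya conjectures*, J. Amer. Math. Soc. 11 (1998).

MSC: Primary 42B10; Secondary 42B20, 26E05, 32B20.

Keywords: Fourier restriction, affine surface measure, convex hypersurfaces, real analytic functions, preparation theorems, decoupling, Strichartz estimates.
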